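\documentclass[a4paper,12pt]{amsart}
\usepackage{times,a4wide,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Dqc}{D_{\rm qc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}

\begin{document}

\title{On the DK-hypothesis up to direct summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

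\begin{abstract}
Let $X$ and $Y$ be birational smooth projective varieties with $K_X\le K_Y$.
Bondal--Orlov and Kawamata conjecture that some functor $D(X)\to D(Y)$, composed with its adjoint, is the identity.
We prove this up to a direct summand, in every dimension and every characteristic:
\emph{the identity of $D(X)$ is a direct summand of the functor given by the graph, composed with its right adjoint}.
In particular this functor is faithful. Conversely, such a splitting forces $K_X\le K_Y$.
In characteristic zero the splitting also holds for log terminal $X$, and so it applies to all minimal models.
We give a variant with group actions which covers the McKay correspondence. The conjecture itself remains open.
\end{abstract}

\keywords{Derived categories, K-equivalence, flops, minimal models, separable functors}
\subjclass{14F08, 14E05, 14E30.}

\maketitle

\section{Introduction}

\subsection{Background}
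Let $f:X\dashrightarrow Y$ be a birational map of smooth projective varieties, and let $W$ be a normal projective variety with birational morphisms
\[
X\xleftarrow{\ p\ } W\xrightarrow{\ q\ } Y,\qquad q=f\circ p .
\]
One writes $X\le_K Y$ if $q^*K_Y-p^*K_X$ is effective, and one calls $X$ and $Y$ \emph{K-equivalent} if this divisor is zero.
The steps of the minimal model program descend in this order, and birational varieties with trivial canonical bundle are K-equivalent.
Bondal and Orlov \cite{BO} and Kawamata \cite{Ka1,Ka3} predict that the order is reflected by the derived
categories.\footnote{Our conventions are listed at the end of this introduction.}

\begin{conj}[DK-hypothesis]
If $X\le_K Y$, there is a fully faithful exact functor $D(X)\to D(Y)$. If $X$ and $Y$ are K-equivalent, there is an equivalence.
\end{conj}

If $f^{-1}$ is a morphism, one can take the pull-back. Beyond this, the conjecture has been proved for standard flips \cite{BO},
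threefold flops \cite{Br}, Mukai flops \cite{Ka1,Nam}, toroidal flips \cite{Ka2}, many wall crossings in geometric invariant theory \cite{HL,BFK},
symplectic resolutions locally over the base \cite{Kal}, and hyperk\"ahler varieties of $K3^{[n]}$-type \cite{MSYZ} and of OG10-type \cite{HS}.
Each of these proofs uses a bound on the dimension of the fibres or some additional structure on $f$.
For an arbitrary K-equivalence in dimension at least four, not even a faithful functor seems to have been known.

There is always an obvious candidate, namely
\[
\Phi=q_*p^*:D(X)\to D(Y),\quad\text{with right adjoint}\quad \Psi=p_*q^! .
\]
It is fully faithful precisely if the unit $\id\to\Psi\Phi$ is an isomorphism. Kawamata and Namikawa found that this fails already for Mukai flops \cite{Ka1,Nam}.

\subsection{Set up and results}
We show that, although the unit need not be invertible, it always has a left inverse.
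Call a kernel $P\in D(X\times Y)$ \emph{split} if the structure sheaf $\OO_{\Delta}$ of the diagonal of $X$ is a direct summand of a convolution $Q\circ P$.
Call it a \emph{birational kernel} for $f$ if, over dense open subsets of $X$ and of $Y$, it is a line bundle on the graph of $f$ (Definition~\ref{def:bir}).

\begin{thm}[=Theorem~\ref{main1}]
Let $f:X\dashrightarrow Y$ be a birational map of smooth projective varieties. The following are equivalent:
\begin{enumerate}
\item $X\le_K Y$;
\item the kernel of $q_*p^*$ is split;
\item some birational kernel for $f$ is split.
\end{enumerate}
\end{thm}

Thus for $X\le_K Y$ the maps $\Hom(E,E')\to\Hom(\Phi E,\Phi E')$ are injective, with left inverses that are natural in $E$ and $E'$.
Moreover, $D(X)$ is recovered as the category of objects of $D(Y)$ with descent data (Corollary~\ref{cor:descent}).
For a K-equivalence both $\Psi\Phi$ and $\Phi\Psi$ contain the identity as a direct summand (Corollary~\ref{cor:Keq}).

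Minimal models are usually singular. Our second result takes care of this.

\begin{thm}[=Theorem~\ref{main2}]
In characteristic zero, let $Y$ be smooth, let $X$ be log terminal, and suppose that $X\le_K Y$. Then the unit of $q_*p^*$ has a natural left inverse.
In particular $q_*p^*:\Perf(X)\to D(Y)$ is faithful.
\end{thm}

These results fall short of the DK-hypothesis. They give faithfulness but not fullness, and for our kernels the complementary summand can be non-zero.

The argument rests on two observations. First, by Serre duality a morphism from $\Psi\Phi$ back to the identity is, on the level of kernels,
the same thing as a morphism $P\otimes\omega_X\to P\otimes\omega_Y$. The inequality $X\le_K Y$ supplies one.
Secondly, $\OO_\Delta$ has only scalar endomorphisms. Whether this morphism splits the unit can therefore be tested at one general point,
and nothing needs to be known about the exceptional locus.

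Both observations have precedents. Comparing Serre functors along the support of a kernel is Kawamata's method for passing from D-equivalence to
K-equivalence \cite{Ka1}. Splitting a unit by showing that a scalar, the quantum dimension, is invertible is the basis of the orbifold
construction of Carqueville and Runkel \cite{CR}. Asking for a left inverse in place of an isomorphism is in the spirit of
Kov\'acs' criterion for rational singularities \cite{Kov}.

Section~\ref{sec:vars} treats finite group actions. In Section~\ref{sec:ex} we discuss
\begin{itemize}
\item minimal and canonical models,
\item birational Calabi--Yau varieties and Mukai flops,
\item crepant resolutions of quotient singularities,
\item a birational map without a split kernel.
\end{itemize}

\begin{notation*}
Varieties are integral and projective over an algebraically closed field $k$. We write $D(X)$ for the bounded derived category of coherent sheaves,
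$\Perf(X)$ for the perfect complexes and $\Dqc(X)$ for the unbounded derived category of quasi-coherent sheaves.
Functors are derived unless we say otherwise. On a product, $\omega_X$ also denotes the pull-back of the canonical bundle of the factor $X$.
The skyscraper sheaf at a closed point $z$ is $k(z)$.
\end{notation*}

\section{Preliminaries}

\subsection{Kernels}\label{sec:kernels}
We refer to \cite[Chapters 3 and 5]{Huy} for the following facts. Let $X$, $Y$ be smooth of dimension $n$.
A kernel $P\in D(X\times Y)$ defines a functor
\[
\Phi_P:D(X)\to D(Y),\qquad E\mapsto {\rm pr}_{Y*}({\rm pr}_X^*E\otimes P).
\]
Convolution of kernels is associative, it satisfies $\Phi_{Q\circ P}\cong\Phi_Q\circ\Phi_P$, and $\OO_\Delta$ is its unit.
The right adjoint of $\Phi_P$ has the kernel
\[
P_R=P^\vee\otimes\omega_X[n].
\]
A smooth variety $Z$ has the Serre functor $S=(-)\otimes\omega_Z[\dim Z]$, with natural isomorphisms $\Hom(A,B)\cong\Hom(S^{-1}B,A)^*$.

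We shall let $P$ act on kernels as well. Put
\[
T:D(X\times X)\to D(X\times Y),\qquad T(A)=P\circ A .
\]
This is the functor with kernel $\OO_\Delta\boxtimes P$, and so its right adjoint is $T^R(B)=P_R\circ B$.
Since $T(\OO_\Delta)=P$, the unit $\eta$ of this adjunction gives a morphism
\[
\eta_\Delta:\OO_\Delta\to P_R\circ P .
\]

\subsection{Split kernels}

\begin{definition}
A kernel $P\in D(X\times Y)$ is \emph{split} if $\OO_\Delta$ is a direct summand of $Q\circ P$ for some $Q\in D(Y\times X)$.
\end{definition}

\begin{lemma}\label{lem:split}
\begin{enumerate}
\item $P$ is split if and only if $\eta_\Delta$ has a left inverse.
\item If $P$ is split, the unit $u:\id\to\Phi_{P_R}\Phi_P$ has a natural left inverse.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\eta_\Delta$ has a left inverse, take $Q=P_R$. Conversely, if $P$ is split, the identity of $D(X\times X)$ is a direct summand of
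$A\mapsto Q\circ T(A)$. Then $T$ is faithful, so its unit is a monomorphism on every object. In a triangulated category monomorphisms split.

(2) By (1) there are natural transformations $i:\id\to\Phi_{P_R}\Phi_P$ and $r:\Phi_{P_R}\Phi_P\to\id$ with $r\circ i=\id$.
By adjunction $i=\Phi_{P_R}(a)\circ u$ for a natural endomorphism $a$ of $\Phi_P$. Hence $r\circ\Phi_{P_R}(a)$ is a left inverse of $u$.
\end{proof}

Let $\Phi$ be any functor with a right adjoint $\Psi$, and suppose that the unit $u$ has a natural left inverse $r$. Then $v\mapsto r\circ\Psi(v)\circ u$
is a natural left inverse of $\Hom(E,E')\to\Hom(\Phi E,\Phi E')$. Such functors are called \emph{separable}.
They satisfy descent. We state this in the form dual to the one in the references.

\begin{proposition}[{\cite[Lemma 2.10]{Bal}, \cite{Chen}}]\label{prop:comonad}
Let $\Phi:\mathcal C\to\mathcal D$ be a functor between idempotent complete categories, with right adjoint $\Psi$.
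If the unit has a natural left inverse, then $\Phi$ induces an equivalence between $\mathcal C$ and the category of comodules in $\mathcal D$
over the comonad $\Phi\Psi$.
\end{proposition}

\subsection{The K-order}\label{sec:Korder}
Let $f:X\dashrightarrow Y$ be a birational map of normal varieties whose canonical divisors are $\QQ$-Cartier, and choose $W$, $p$, $q$ as in the introduction.
Define $K_X$ and $K_Y$ by the same rational $n$-form. We write $X\le_K Y$ if $q^*K_Y-p^*K_X$ is effective. This depends on $f$, but not on $W$.

Suppose that $X$ and $Y$ are smooth. The identification of rational $n$-forms is then a rational homomorphism of line bundles
\[
\sigma:p^*\omega_X\dashrightarrow q^*\omega_Y
\]
with divisor $q^*K_Y-p^*K_X$. As $W$ is normal, $X\le_K Y$ means that $\sigma$ is regular, and K-equivalence means that $\sigma$ is an isomorphism.

\section{Birational kernels and canonical bundles}\label{sec:key}

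In this section $f:X\dashrightarrow Y$ is a birational map of smooth varieties of dimension $n$.

\begin{definition}\label{def:bir}
An object $P\in D(X\times Y)$ is a \emph{birational kernel} for $f$ if there are dense open subsets $U\subset X$, $V\subset Y$ such that
\begin{enumerate}
\item $f$ restricts to an isomorphism $U\to V$, with graph $\Gamma_U$;
\item the restriction of $P$ to $(U\times Y)\cup(X\times V)$ is a line bundle on $\Gamma_U$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:graph}
Let $\nu=(p,q):W\to X\times Y$. Then $\nu_*\OO_W$ is the kernel of $q_*p^*$, and it is a birational kernel for $f$.
Indeed, it suffices to take $U$ and $V$ so small that $p^{-1}(U)=q^{-1}(V)$ maps isomorphically onto both.
\end{example}

The derived dual of a line bundle on a smooth subvariety of codimension $n$ is a line bundle on that subvariety, placed in degree $n$.
So if $P$ is a birational kernel for $f$, then $P_R$ is a birational kernel for $f^{-1}$, with the same open sets.

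The main results in the smooth case all come from the next criterion.

\begin{proposition}\label{key}
A birational kernel $P$ is split if and only if there is a morphism
\[
s:P\otimes\omega_X\to P\otimes\omega_Y
\]
which is non-zero at the generic point of $\Gamma_U$.
\end{proposition}

\begin{proof}
Let $\Delta_U$ be the diagonal of $U$. For a closed point $x\in U$ put $y=f(x)$, and let $\ev_x:\OO_\Delta\to k(x,x)$ be the evaluation map.

\noindent{\it Step 1.} We describe $T$ and $T^R$ over the open sets. By Definition~\ref{def:bir}, the restriction of $T(A)$ to $X\times V$ is obtained by
restricting $A$ to $X\times U$, tensoring with a line bundle and applying the isomorphism $\id\times f$. The same holds for $T^R$, with $f^{-1}$ in place of $f$.
In particular, over $X\times U$ the object $T^R(P)=P_R\circ P$ is a line bundle on $\Delta_U$. We also have
\[
T(k(x,x))\cong k(x,y),\qquad T^R(k(x,y))\cong k(x,x).
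\]
Below we use that a morphism into a skyscraper sheaf is determined by its restriction to any neighbourhood of the point.

\noindent{\it Step 2.} We show that $\eta_\Delta$ is non-zero on $\Delta_U$. The unit $\eta_{k(x,x)}$ is adjoint to the identity of $k(x,y)$, so it is non-zero.
Its source and target are both isomorphic to $k(x,x)$, so it is an isomorphism. By naturality
\[
T^RT(\ev_x)\circ\eta_\Delta=\eta_{k(x,x)}\circ\ev_x\ne0 .
\]
Hence $\eta_\Delta$ does not vanish in a neighbourhood of $(x,x)$.

\noindent{\it Step 3.} We determine the morphisms in the opposite direction. For $B\in D(X\times X)$, Serre duality on $X\times X$, adjunction,
and Serre duality on $X\times Y$ give isomorphisms
\begin{equation}\label{eq:serre}
\begin{aligned}
\Hom(T^RP,B)&\cong\Hom(S^{-1}B,T^RP)^*\\
&\cong\Hom(TS^{-1}B,P)^*\cong\Hom(S^{-1}P,TS^{-1}B),
\end{aligned}
\end{equation}
which are natural in $B$. Now
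\[
S^{-1}P=P\otimes\omega_X^{-1}\otimes\omega_Y^{-1}[-2n],\qquad TS^{-1}\OO_\Delta\cong P\otimes\omega_X^{-2}[-2n].
\]
So, after a twist and a shift, \eqref{eq:serre} with $B=\OO_\Delta$ is a bijection between morphisms
\[
r:P_R\circ P\to\OO_\Delta\qquad\text{and}\qquad s:P\otimes\omega_X\to P\otimes\omega_Y .
\]
Let $r$ and $s$ correspond. By naturality, $\ev_x\circ\, r$ corresponds to $TS^{-1}(\ev_x)\circ s$, up to the same twist and shift.
By Step 1, near $(x,y)$ the morphism $TS^{-1}(\ev_x)$ is the evaluation of a line bundle on $\Gamma_U$ at $(x,y)$.
Therefore $r$ vanishes at the point $(x,x)$ if and only if $s$ vanishes at the point $(x,y)$.
Letting $x$ vary, we see that $r$ is non-zero on $\Delta_U$ if and only if $s$ is non-zero on $\Gamma_U$.

\noindent{\it Step 4.} The composition $r\circ\eta_\Delta$ lies in $\End(\OO_\Delta)=k$, and this scalar can be computed over $X\times U$.
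There $\eta_\Delta$ and $r$ are homomorphisms of line bundles on the integral scheme $\Delta_U$.
By Steps 2 and 3 the scalar is non-zero precisely if $s$ is non-zero on $\Gamma_U$. We conclude by Lemma~\ref{lem:split}(1).
\end{proof}

\section{The main results}

\begin{theorem}\label{main1}
Let $f:X\dashrightarrow Y$ be a birational map of smooth projective varieties. The following are equivalent:
\begin{enumerate}
\item $X\le_K Y$;
\item the kernel $\nu_*\OO_W$ of $q_*p^*$ is split;
\item some birational kernel for $f$ is split.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1) and put $P=\nu_*\OO_W$. Then $\sigma$ is regular. By the projection formula $\nu_*(\sigma)$ is a morphism $P\otimes\omega_X\to P\otimes\omega_Y$,
and it is an isomorphism on $\Gamma_U$. So (2) follows from Proposition~\ref{key}. By Example~\ref{ex:graph}, (2) implies (3).

Assume that $P$ is a split birational kernel, and let $s$ be as in Proposition~\ref{key}.
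Let $\mathcal F$ be the underived pull-back of the sheaf $\mathcal H^0(P)$ to $W$, modulo its torsion.
This sheaf has rank one, and $s$ induces a non-zero homomorphism
\[
\mathcal F\otimes p^*\omega_X\to\mathcal F\otimes q^*\omega_Y .
\]
At the generic point this is multiplication by $\varphi\sigma$, for a non-zero rational function $\varphi$.
Since $W$ is normal, $\mathcal F$ is free of rank one at every point of codimension one. Hence $\varphi\sigma$ has no poles, and so it is regular on $W$.

Let $X'\subset X$ be the largest open set over which $p$ is an isomorphism. Its complement has codimension at least two.
On $X'$ the map $f$ is a morphism, and $\sigma^{-1}:f^*\omega_Y\to\omega_X$ is the pull-back of forms, which is regular.
So $\varphi=\sigma^{-1}\circ(\varphi\sigma)$ is regular on $X'$, and therefore constant. It follows that $\sigma$ is regular, which is (1).
\end{proof}

For a K-equivalence the situation is symmetric. Moreover, the complementary summand either vanishes or causes exponential growth.

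\begin{corollary}\label{cor:Keq}
Let $X$ and $Y$ be smooth and K-equivalent. Put $P=\nu_*\OO_W$, $\Phi=\Phi_P$ and $\Psi=\Phi_{P_R}$.
\begin{enumerate}
\item There are decompositions
\[
P_R\circ P\cong\OO_{\Delta_X}\oplus N,\qquad P\circ P_R\cong\OO_{\Delta_Y}\oplus N',
\]
with $N$ supported on $(X\setminus U)^2$ and $N'$ supported on $(Y\setminus V)^2$. In particular $\Phi$ and $\Psi$ are both faithful.
\item Let $G$ be a classical generator of $D(X)$. Either $\Phi$ is an equivalence, or
\[
\sum_i\dim\Hom\bigl(G,(\Psi\Phi)^mG[i]\bigr)\ge 2^m\quad\text{for all } m\ge0 .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The first decomposition follows from Theorem~\ref{main1} and Lemma~\ref{lem:split}. Since $\sigma$ is an isomorphism, we have $P\otimes\omega_X\cong P\otimes\omega_Y$.
This gives $P_R\otimes\omega_Y\cong P_R\otimes\omega_X$, so that $P_R$ is split by Proposition~\ref{key}. It also gives
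\[
(P_R)_R=P\otimes\omega_X^{-1}\otimes\omega_Y\cong P,
\]
whence the second decomposition. Over $(U\times X)\cup(X\times U)$ the object $P_R\circ P$ is a line bundle on $\Delta_U$, so $N$ vanishes there. The same applies to $N'$.

(2) Write $\NN=\Phi_N$, so that $\Psi\Phi\cong\id\oplus\,\NN$. Suppose first that $\NN G=0$. Then $\NN=0$.
The unit is a split monomorphism between isomorphic objects of a category with finite-dimensional Hom spaces, and so it is an isomorphism.
Therefore $\Psi$ kills the cone of the counit. As $\Psi$ is faithful, this cone is zero and $\Phi$ is an equivalence.

Suppose next that $\NN G\ne0$. Since $(P_R)_R\cong P$, the functor $\Psi\Phi$ is adjoint to itself. Subtracting $\dim\Hom(E,E')$ from both sides of the adjunction, we find
\[
\dim\Hom(\NN E,E')=\dim\Hom(E,\NN E')
\]
for all $E,E'$. With $E'=\NN E$ this shows that $\NN E\ne0$ implies $\NN^2E\ne0$. Hence $\NN^jG\ne0$ for all $j$, and so $\Hom(G,\NN^jG[i])\ne0$ for some $i$.
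It remains to note that $(\Psi\Phi)^mG$ is a direct sum of $2^m$ objects of the form $\NN^jG$.
\end{proof}

We now allow $X$ to be singular. Serre duality on $X\times X$ is then no longer available in the form used above, and we write down the left inverse directly.

\begin{theorem}\label{main2}
Let $f:X\dashrightarrow Y$ be a birational map of projective varieties in characteristic zero. Suppose that
\begin{enumerate}
\item $Y$ is smooth;
\item $X$ is normal, $K_X$ is $\QQ$-Cartier and $X$ has log terminal singularities;
\item $X\le_K Y$.
\end{enumerate}
Let $W$ be a log resolution of $X$ which dominates $Y$. Let $\Phi=q_*p^*:\Dqc(X)\to\Dqc(Y)$, with right adjoint $\Psi=p_*q^!$.
Then the unit $u:\id\to\Psi\Phi$ has a natural left inverse. In particular
\begin{enumerate}
\item[(a)] $\Phi:\Perf(X)\to D(Y)$ is faithful;
\item[(b)] every object of $D(X)$ is a direct summand of $\Psi(F)$ for some $F\in D(Y)$.
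\end{enumerate}
\end{theorem}

\begin{proof}
Put $\omega_q=\OO_W(K_W-q^*K_Y)$. As $W$ and $Y$ are smooth, Grothendieck duality \cite{Nee} says that $q^!=\omega_q\otimes q^*(-)$ is right adjoint to $q_*$.
Choose $U$ and $V$ as in Example~\ref{ex:graph}.

\noindent{\it Step 1.} We construct a morphism $t:p_*\omega_q\to\OO_X$ which is an isomorphism over $U$.
Let $A=K_W-p^*K_X$. By (2) the divisor $\lceil A\rceil$ is effective and $p$-exceptional, so the underived direct image of $\OO_W(\lceil A\rceil)$ is $\OO_X$.
We have $\lceil A\rceil=K_W+\lceil -p^*K_X\rceil$, where $-p^*K_X$ is $p$-nef and $p$-big and its fractional part has simple normal crossing support.
So the higher direct images are zero by relative Kawamata--Viehweg vanishing \cite[Theorem 1-2-3]{KMM}. By (3),
\[
K_W-q^*K_Y\le A\le\lceil A\rceil .
\]
We let $t$ be the direct image of the inclusion $\omega_q\subset\OO_W(\lceil A\rceil)$.

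\noindent{\it Step 2.} For $E\in\Dqc(X)$ define $r_E$ as the composition
\[
\Psi\Phi E=p_*(\omega_q\otimes q^*q_*p^*E)\longrightarrow p_*(\omega_q\otimes p^*E)\cong p_*\omega_q\otimes E\xrightarrow{\ t\otimes\id\ }E .
\]
The first arrow comes from the counit $q^*q_*\to\id$, and the isomorphism is the projection formula.
Then $\theta=r\circ u$ is an endomorphism of the identity functor which commutes with shifts.

\noindent{\it Step 3.} We show that $\theta$ is invertible. Let $x\in U$ be a closed point, with preimage $w\in W$, and put $y=f(x)$.
Both $p$ and $q$ are isomorphisms over neighbourhoods of $x$ and $y$. So for $E=k(x)$ all objects in Step 2 are isomorphic to $k(x)$, and $r_E$ is an isomorphism.
The unit $u_E$ is adjoint to the identity of $\Phi E=q_*k(w)=k(y)$, so it is non-zero. Hence $\theta_{k(x)}\ne0$.

Let $L$ be a line bundle on $X$. Then $\theta_L\in\End(L)=k$. Naturality with respect to a surjection $L\to k(x)$ shows that $\theta_L\ne0$, so $\theta_L$ is invertible.
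For an arbitrary $E$, naturality now shows that $\theta_E$ acts bijectively on $\Hom(L[i],E)$ for all $L$ and all $i$.
Since $X$ is projective, the line bundles generate $\Dqc(X)$ \cite{Nee}, and so the cone of $\theta_E$ is zero.
Thus $\theta^{-1}\circ r$ is a natural left inverse of $u$. This also proves (a).

\noindent{\it Step 4.} We prove (b). Let $E\in D(X)$. The complex $\Phi E$ is bounded above and has coherent cohomology, so $F=\tau_{\ge -m}\Phi E$ belongs to $D(Y)$.
The cohomology of $\Psi(\tau_{<-m}\Phi E)$ lies in degrees less than $\dim X-m$. For large $m$ we therefore have $\Hom(\Psi(\tau_{<-m}\Phi E),E)=0$,
and $r_E$ factors through $\Psi(F)$. Then so does the automorphism $\theta_E$.
\end{proof}

\begin{corollary}\label{cor:descent}
If $X$ and $Y$ are smooth and $X\le_K Y$, then $q_*p^*$ identifies $D(X)$ with the category of comodules in $D(Y)$ over $\Phi\Psi$.
In the situation of Theorem~\ref{main2} the same holds for $\Dqc(X)$ and $\Dqc(Y)$.
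\end{corollary}

\begin{proof}
All these categories are idempotent complete. Combine Proposition~\ref{prop:comonad} with Theorem~\ref{main1} and Lemma~\ref{lem:split}(2),
respectively with Theorem~\ref{main2}.
\end{proof}

Some consequences of the DK-hypothesis are insensitive to direct summands, and these now hold unconditionally.
Let $\langle G\rangle_{d+1}$ consist of the objects built from $G$ using finite sums, shifts, direct summands and at most $d$ cones.
The \emph{Rouquier dimension} of $X$ is the least $d$ such that $D(X)=\langle G\rangle_{d+1}$ for some $G$ \cite{Rou}.
For smooth $X$, the \emph{diagonal dimension} is the least $d$ such that $\OO_\Delta\in\langle G\boxtimes G'\rangle_{d+1}$ for some $G,G'\in D(X)$ \cite{BF}.

\begin{corollary}\label{cor:dim}
If $X$ and $Y$ are smooth and $X\le_K Y$, each of these dimensions is at most as large for $X$ as for $Y$.
In particular both are invariants of K-equivalence, in every characteristic.
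\end{corollary}

\begin{proof}
Put $P=\nu_*\OO_W$. Every $E\in D(X)$ is a summand of $\Psi\Phi E$. So $D(Y)=\langle G\rangle_{d+1}$ implies $D(X)=\langle\Psi G\rangle_{d+1}$.
The exact functor $A\mapsto P_R\circ A\circ P$ from $D(Y\times Y)$ to $D(X\times X)$ preserves external products.
It sends $\OO_{\Delta_Y}$ to $P_R\circ P$, which has $\OO_{\Delta_X}$ as a summand.
\end{proof}

\section{Variants with group actions}\label{sec:vars}

Let $G$ and $H$ be finite groups whose orders are invertible in $k$, acting faithfully on smooth $n$-dimensional varieties $X$ and $Y$.
Let $f:X/G\dashrightarrow Y/H$ be birational. Choose dense open subsets $U\subset X/G$ and $V\subset Y/H$ over which the actions are free and which $f$ identifies.
Take the inverse image of the graph of $f|_U$ in $X\times Y$, and let $\nu=(p,q):W\to X\times Y$ be the normalization of its closure. Here $W$ may be disconnected.

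The maps $p$ and $q$ are generically \'etale. So, as in Section~\ref{sec:Korder}, we have a rational homomorphism $\sigma:p^*\omega_X\dashrightarrow q^*\omega_Y$,
which is now $G\times H$-invariant. We write $[X/G]\le_K[Y/H]$ if it is regular.

Kernels in this setting are objects of the equivariant category $D^{G\times H}(X\times Y)$, and convolution includes taking invariants under the group of the middle factor.
The unit for convolution on the side of $X$ is
\[
I=\bigoplus_{g\in G}\OO_{\Gamma_g},
\]
where $\Gamma_g$ is the graph of $g$. The formulas of Section~\ref{sec:kernels} for Serre functors and adjoints remain valid; see \cite[Section 4]{BKR} and \cite{Pl}.

\begin{theorem}\label{main1Bis}
Suppose that $[X/G]\le_K[Y/H]$ and put $P=\nu_*\OO_W$. Then $I$ is a direct summand of $P_R\circ P$.
In particular the functor
\[
D^G(X)\to D^H(Y),\qquad E\mapsto(q_*p^*E)^G,
\]
is separable.
\end{theorem}

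\begin{proof}
We follow the proof of Proposition~\ref{key}, with $I$ in place of $\OO_\Delta$ and with structure sheaves of free orbits in place of skyscraper sheaves.
Over the free loci, equivariant sheaves are the same as sheaves on the quotients. There $I$ becomes $\OO_{\Delta_U}$ and $P$ becomes the structure sheaf of the graph of $f|_U$.
So Steps 1--3 are unchanged. They show that the equivariant morphism $s=\nu_*(\sigma)$ corresponds to a morphism $r:P_R\circ P\to I$
whose composition with the unit is non-zero over $U\times U$.

It remains to see that $\End(I)=k$. The sheaf $I$ is induced from $\OO_\Delta$ along the diagonal embedding $G\subset G\times G$. Hence
\[
\End(I)=\Bigl(\bigoplus_{g\in G}\Hom(\OO_\Delta,\OO_{\Gamma_g})\Bigr)^G .
\]
The action is faithful, so $\Gamma_g\ne\Delta$ for $g\ne1$, and only $g=1$ contributes.
\end{proof}

\section{Examples}\label{sec:ex}

For simplicity we take $k=\mathbf C$.

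\subsection{Minimal and canonical models}
Let $X$ have canonical singularities and nef canonical divisor, and let $Y$ be any smooth projective variety birational to $X$.
On a common resolution put $B=q^*K_Y-p^*K_X$. Then $-B$ is $q$-nef, and $q_*B=q_*(K_W-p^*K_X)$ is effective.
By the negativity lemma \cite[Lemma 3.39]{KM} $B$ is effective, so Theorem~\ref{main2} applies.
Thus $\Perf(X)$ admits a separable functor to the derived category of every smooth projective birational model.

Likewise, if $X$ is reached from a smooth $Y$ by divisorial contractions and flips, then $X$ is terminal and $X\le_K Y$ \cite[Section 3.7]{KM}.
So Theorem~\ref{main2} applies at every stage of the minimal model program.

\subsection{Calabi--Yau varieties and Mukai flops}
Two birational smooth projective varieties with nef canonical bundle are K-equivalent, by the previous argument. So Corollary~\ref{cor:Keq} applies to
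birational Calabi--Yau varieties of any dimension. No factorization into flops is needed.

For a Mukai flop in dimension at least four, with $W$ the common blow-up, $q_*p^*$ is not fully faithful \cite{Ka1,Nam}.
It is nevertheless faithful. Here $N\ne0$, and the second alternative in Corollary~\ref{cor:Keq}(2) occurs.

\subsection{Crepant resolutions of quotient singularities}
Let $H$ act faithfully on a smooth projective variety $Y$, in such a way that every stabilizer acts on the tangent space with determinant one.
Let $X\to Y/H$ be a projective crepant resolution. Both $\omega_X$ and $\omega_Y$ are pull-backs of $\omega_{Y/H}$, and so $\sigma$ is an isomorphism.
Theorem~\ref{main1Bis} then gives separable functors
\[
D(X)\to D^H(Y)\qquad\text{and}\qquad D^H(Y)\to D(X).
\]
The theorem of Bridgeland, King and Reid \cite{BKR} gives an equivalence, but it requires $X$ to be the $H$-Hilbert scheme and $\dim X\times_{Y/H}X\le n+1$.
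Neither condition is needed here.

\subsection{The quadratic transformation of the plane}
Let $f:\PP^2\dashrightarrow\PP^2$ be the standard quadratic transformation. On its graph $q^*K_Y-p^*K_X$ is the sum of the three $p$-exceptional curves
minus the sum of the three $q$-exceptional curves. By Theorem~\ref{main1} no birational kernel for $f$ is split, although the two derived categories are the same.

\end{document}
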